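\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\hyp}{\mu_{\mathrm{hyp}}}
\newcommand{\vol}{\widehat{\mathrm{vol}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}

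\begin{document}

\title[Rational points on Atkin--Lehner quotients of prime level]{A uniform bound for the rational points on\\ Atkin--Lehner quotients of prime level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that, for every sufficiently large prime $N$, the Atkin--Lehner quotient $X_0(N)^*=X_0(N)^+$ has at most four $\Q$-rational points besides the cusp and the CM points. It therefore has at most $18$ rational points, while it has at least $14$ for infinitely many primes $N$. Points of height above $N^{1/2+\delta}$ are handled by a Vojta-type inequality on $X_0(N)^2$, combined with the theorems of Gross--Zagier and Kolyvagin--Logach\"ev. Points of smaller height are handled by Runge's method, applied to two points at once.
\end{abstract}

\maketitle

\section{Introduction}

For a positive integer $N$, let $X_0(N)$ be the compact modular curve classifying cyclic isogenies of degree $N$, and let $X_0(N)^*$ be its quotient by the group of Atkin--Lehner involutions. When $N$ is prime, this group is generated by the involution $w_N$ that dualizes an isogeny, and the quotient is also written $X_0(N)^+$. A rational point of $X_0(N)^*$ is \emph{exceptional} if it is neither a cusp nor a CM point. Exceptional points give non-CM $\Q$-curves, that is, non-CM elliptic curves isogenous to all their Galois conjugates.

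Elkies \cite{Elk04} conjectured that exceptional points occur for only finitely many $N$. They do occur at the prime levels $73$, $103$, $137$, $191$ and $311$ \cite{Gal99}. Chabauty methods have determined $X_0(N)^*(\Q)$ whenever the curve is hyperelliptic, a project completed in \cite{ACKP}, and for prime levels of genus $2$ to $6$; see \cite{AABCCKW,BDMTV}. More recent computations are in \cite{ADK26,AHS26}.

Less is known as $N$ grows. For non-squarefree levels, Hashimoto, Keller and Le Fourn \cite{HKL25} use quotients of rank $0$ to prove an integrality theorem. For prime levels no such quotient of the Jacobian is expected to exist. Dogra and Le Fourn \cite{DLF21} showed that the quadratic Chabauty set is nevertheless finite. The available bounds for the number of points, including those for arbitrary curves \cite{DGH21}, grow with $N$. Parent \cite{Par18} bounded the heights of quadratic points on $X_0(N)$ under Brumer's conjecture, but his theorem excludes the points above $X_0(N)^*(\Q)$.

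We prove the conjecture of Elkies for prime levels up to at most four points per level.

\begin{maintheorem}
For every sufficiently large prime $N$, the curve $X_0(N)^*$ has at most four exceptional rational points. The associated $\Q$-curves lie in at most three geometric isogeny classes, and at most two of the points have non-integral $j$-invariants. Moreover,
\[ \#X_0(N)^*(\Q)\le 18 . \]
\end{maintheorem}

\begin{remark}
By Faltings' theorem for the remaining levels, one absolute constant bounds $\#X_0(N)^*(\Q)$ for all primes $N$ for which the genus is at least $2$. The number $18$ cannot be lowered below $14$; see Appendix~\ref{app}.
\end{remark}

\begin{remark}
We do not prove the full conjecture, since our arguments compare exceptional points with each other and cannot exclude a single one. Turcas \cite{Tur26} shows that the Bombieri--Lang conjecture would exclude all of them at large prime level. He also reports an announcement by Alp\"oge, of 7 December 2026, of a proof of that conjecture and of a uniform bound for prime isogeny degrees. According to this report the statements, but not the proofs, have been released. We use nothing from the announcement.
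\end{remark}

Fix a small absolute constant $\delta>0$. We show that at most two exceptional points have $j$-height at least $N^{1/2+\delta}$ (Proposition~\ref{three}), and that at most two have smaller height (Proposition~\ref{two}). For a positive proportion of newforms, the components of all rational points in the Jacobian are collinear. We play this against an inequality modelled on those of Mumford \cite{Mum65} and Vojta \cite{Voj91}. The main difficulty is to make that inequality valid almost down to height $\sqrt N$, where Runge's method takes over.

Several other ideas are borrowed. Proposition~\ref{heights}(b) is a real analogue of the quadratic Chabauty identity \cite{BD18}, and it involves the Chow--Heegner points of \cite{DLF21}. Recognizing modular curves by their behaviour under Hecke correspondences goes back to Edixhoven \cite{Edi98}. Runge's method was combined with isogeny estimates by Bilu and Parent \cite{BP11}. Our use of two isogenies near a cusp parallels the $G$-function argument of Daw and Orr \cite{DO}, which builds on work of Andr\'e.

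Sections~\ref{ssec:heights} to~\ref{ssec:curves} collect estimates for heights and correspondences, and Section~\ref{ssec:vojta} proves the Vojta-type inequality. Sections~\ref{sec:large} and~\ref{sec:small} treat points of large and of small height. Appendix~\ref{app} counts the CM points.

\section{Methods used}

From now on $N$ is a large prime, $X=X_0(N)$ has genus $g$ and Jacobian $J$, and $w=w_N$. Put $\theta=2g/(N+1)$, which tends to $1/6$. Implied constants are absolute, $A\lesssim B$ means $A\ll_\varepsilon N^\varepsilon B$ for all $\varepsilon>0$, and $o(1)$ refers to $N\to\infty$, uniformly in all points. For $x\in X(\Qb)$, let $h(x)$ be the absolute logarithmic height of $j(x)\in\mathbb P^1$, formed with the Euclidean norm at infinite places. Sums $\sum_v$ over the places of a number field carry the weights used for absolute heights.

By \cite{Rib75}, $\T=\End(J_{\Qb})\otimes\R$ is the real Hecke algebra. An element $T$ is thus a tuple $(T_f)$ of real numbers indexed by the $g$ newforms $f$. We put
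\[ \tr T=\sum_fT_f,\qquad \|T\|_2^2=\frac1g\tr T^2,\qquad \|T\|_\infty=\max_f|T_f| . \]
The \emph{class} of a divisor $D$ is the image of $D-(\deg D)\infty$ in $J(\Qb)\otimes\R$, and we denote it by $D$ too. Both cusps have class $0$. The N\'eron--Tate pairing given by the Poincar\'e bundle is $\ip{\,}{\,}$, with norm $|\cdot|$. A class $x$ is the orthogonal sum of its $\T$-components $x_f$.

\begin{theorem}[Kowalski--Michel \cite{KM00}; Gross--Zagier \cite{GZ86}, Kolyvagin--Logach\"ev \cite{KL90}]\label{rankone}
For large $N$, at least $0.35\,g$ newforms $f$ satisfy $\operatorname{ord}_{s=1}L(f,s)=1$. For each of them $w_f=1$, and the $f$-component of $J(\Q)\otimes\R$ is a line.
\end{theorem}

\begin{theorem}\label{isog}
Let $E_1,\dots,E_4$ be elliptic curves over a number field $k$ of degree at most $d$, with $j$-invariants of height at most $h$, where $d,h\ge2$.
\begin{itemize}
\item[(a)] \textup{(\cite[Th\'eor\`eme 1.4]{GR14})} If $E_1$ and $E_2$ are geometrically isogenous, some isogeny between them has degree $\ll d^2(h+\log d)^2$.
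\item[(b)] \textup{(\cite{Paz19})} An isogeny of degree $m$ changes the height of the $j$-invariant by $O(\log 2m)$.
\item[(c)] \textup{(\cite[Proposition 1]{MW93})} If the $E_i$ are non-CM and pairwise geometrically non-isogenous, the image of $\mathrm{Gal}(\Qb/k)$ acting on $\prod E_i[n]$ contains $\SL_2(\F_n)^4$ for all primes $n>(dh)^{O(1)}$.
\end{itemize}
\end{theorem}

\subsection{Heights and Green functions}\label{ssec:heights}

We use adelic line bundles \cite{Zha95,YZ}, written additively. Let $\bar\xi=\frac1{N+1}j^*\overline{\cO(1)}$, where $\cO(1)$ has its standard model and the Fubini--Study metric. This bundle is nef, its height function is $h/(N+1)$, and its curvatures $\mu_v$ are probability measures. In $\Pic(X)\otimes\Q$ we have $\xi=\cO(\infty)$. Write $\bar\xi_i=p_i^*\bar\xi$ for its pull-backs to $X\times X$.

For $T\in\T$, let $\bar\Gamma_T$ be the pull-back to $X\times X$ of the canonically metrized Poincar\'e bundle with height function $\ip{Tx}{y}$. It is linear in $T$ and flat on the fibres of both projections. Its restriction $\bar\Theta_T$ to the diagonal $\Delta$ has degree $2\tr T$, and is nef if all $T_f\ge0$. Let $c_T$ be minus the class of $\Theta_T$. The curvature $\beta_v$ of $\bar\Theta=\bar\Theta_1$ is $2g$ times the canonical measure of Arakelov or, at finite places, of Zhang \cite{Zha93}.

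Let $g_v(x,y)$ be the Green function of $\mu_v$, with singularity $-\log|x-y|_v$ and with $\mu_v$-integral zero.

\begin{lemma}\label{green}
For $v\ne N,\infty$ we have $g_v\ge0$ and $\int g_v(x,y)\beta_v(y)=0$. For $v=N,\infty$ we have
\[ g_v\ge-O\Big(\frac{\log N}N\Big),\qquad \int|g_v(x,y)|\,\beta_v(y)\ll\log N . \]
\end{lemma}

\begin{proof}
At a good place, both measures are supported at the point of the Berkovich curve given by the smooth special fibre, and $g_v$ is an intersection multiplicity.

At $N$ the reduction graph has two vertices, joined by $g+1$ edges of length at most $3\log N$ \cite{DR73}, and $\mu_N$ is supported on the vertices. The function $g_N$ is the Green function of the graph plus a non-negative term, which vanishes if one argument lies on the graph. The Green function of the graph is $G(x,y)+R\,\phi(x)\phi(y)$. Here $G$ is the Green function with zero boundary values at both vertices, $R\ll(\log N)/N$ is the resistance between the vertices, and $\phi$ is affine on the edges, with oscillation $1$ and $\mu_N$-integral $0$. We have $0\le G\ll\log N$, and $G=0$ unless $x,y$ lie on the same open edge. The measure $\beta_N$ is supported on the graph and gives each open edge mass at most $2$. Both assertions follow.

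At infinity, $g_\infty=\int_0^\infty(K_t-\frac1{N+1})\,dt$, where $K_t\ge0$ is the heat kernel of the pull-back of the Fubini--Study metric. Summing $K_t(x,\cdot)$ over a fibre of $j$ gives the heat kernel of the sphere, so $K_1\ll1$. The area form is bounded by a constant times the hyperbolic form $\hyp$, and the Dirichlet integral is conformally invariant. Selberg's bound $\lambda_1\ge3/16$ therefore gives a spectral gap independent of $N$. Hence $K_t-\frac1{N+1}=O(e^{-ct})$ for $t\ge1$, with $c>0$ absolute. Splitting the integral at $t=c^{-1}\log N$ proves the lower bound.

Let $Y$ be the imaginary part of the representative of $j(z)$ in the standard fundamental domain. We claim that $\beta_\infty\ll e^{-Y/N}\hyp$. For $Y\le2$ this is the mean value inequality for cusp forms. Near a cusp of width $m\in\{1,N\}$, the region $Y>1$ is the unit disc in the coordinate $s=e^{2\pi i(\tau-i)/m}$. The Bergman form of $X$ is at most that of the disc, which is a constant times $|ds|^2/(1-|s|^2)^2$. This gives the claim for $Y\ge2$.

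The measure $e^{-Y/N}\hyp$ is the pull-back of a measure $\nu$ of bounded mass on the sphere. The sum of $g_\infty(x,\cdot)$ over $j^{-1}(t)$ is the spherical Green function $g_0(j(x),t)$. By the lower bound just proved,
\[ \int|g_\infty|\,\beta_\infty\ll\log N+\int|g_0(j(x),t)|\,\nu(t)\ll\log N+\int_1^\infty e^{-Y/N}\frac{dY}Y\ll\log N.\qedhere \]
\end{proof}

\begin{proposition}\label{heights}
Let $x,y\in X(\Qb)$ and $T\in\T$.
\begin{itemize}
\item[(a)] If $x\neq y$, then $\ip xy\le\big(h(x)+h(y)+O(\log N)\big)/(N+1)$.
\item[(b)] $\ip{Tx}x=\frac{2\tr T}{N+1}h(x)+\ip{c_T}x+O(\|T\|_\infty\log N)$.
\item[(c)] $|c_1|^2\ll\log N$ and $|x|^2=\theta h(x)+O\big(\sqrt{h(x)\log N}+\log N\big)$.
\item[(d)] $|\bar\xi_i\cdot\bar\Gamma_T^2|\lesssim\|T\|_2^2$ for $i=1,2$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Apply Lemma~\ref{green} to the Faltings--Hriljac formula
\[ \ip xy=\frac{h(x)+h(y)}{N+1}-\bar\xi^2-\sum_vg_v(x,y). \]

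(b) A flat metric on $\Theta_T-2(\tr T)\xi$ has height function $\ip{c_T}x$ up to a constant. The given metric differs from a flat one by the potentials $\int g_v(x,\cdot)\,c_1(\bar\Theta_T)_v$. The curvature of $\bar\Theta_T$ lies between $\pm\|T\|_\infty\beta_v$, so Lemma~\ref{green} bounds these potentials. Taking $x=\infty$ bounds the constant.

(c) The class $c_1$ is minus the canonical class. By the Riemann--Hurwitz formula it equals $\frac23Z_3+\frac12Z_2$, where $Z_e$ is the sum of the at most two elliptic points of order $e$. For an elliptic point $z$, parts (b) and (a) give $|z|^2\le\frac23|z|^2+O(\log N)$. This bounds $c_1$, and (b) gives the rest.

(d) The Faltings--Hriljac formula in families identifies the Deligne pairing of $\bar\Gamma_T$ with itself, along either projection, with $-\bar\Theta_{T^2}$. So we must bound $\bar\xi\cdot\bar\Theta_{T^2}$. Compute it with the section of $j^*\cO(1)$ vanishing at the cusps. The cusps have height $0$, and $|j|_v\le1$ on the support of $\beta_v$ for finite $v$. Thus
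\[ (N+1)\,\bar\xi\cdot\bar\Theta_{T^2}=\sum_f\frac{T_f^2}{\|f\|^2}\int_X\log(1+|j|^2)\,|f|^2\,dx\,dy, \]
where $\|f\|^2=\int_X|f|^2dx\,dy$. Use $w$ to move the cusp $0$ to $\infty$. By Deligne's bound, each integral is
\[ \ll\|f\|^2+N\sum_n|a_n(f)|^2\int_{1/N}^\infty ye^{-4\pi ny}dy\lesssim\|f\|^2+N . \]
Finally $N\lesssim\|f\|^2$ by \cite{HL94}.
\end{proof}

\subsection{Modular correspondences}

An irreducible curve in $X\times X$ is \emph{modular} if it is the closure of the image of the graph of an element of $\mathrm{GL}_2^+(\Q)$. It has the same degree $\deg C$ over both factors. For $N\nmid n$, let $C_n$ be the correspondence of cyclic $n$-isogenies, of degree $\psi(n)=n\prod_{\ell\mid n}(1+1/\ell)$. By the Iwahori decomposition at $N$, every modular curve other than the $C_n$ and $wC_n$ has degree at least $N$.

Let $\cC$ be the set of modular curves of degree at most $g$. For formal real sums $A=\sum a_CC$ and $B=\sum b_CC$ over $\cC$, put
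\[ \deg A=\sum|a_C|\deg C,\qquad (A,B)=\sum a_Cb_C\deg C,\qquad [A]=(A,A)^{1/2}. \]
The operator induced by $A$ is also called $A$. It satisfies $\|A\|_\infty\le\deg A$.

\begin{lemma}\label{hecke}
\textup{(a)} With $\gamma=\deg A\deg B/N$, we have
\[ \Big|\frac1g\tr(AB)-(A,B)\Big|\lesssim\gamma+\sqrt{\gamma[A][B]} . \]
\textup{(b)} If $\deg A\le\sqrt N$, then $|c_A|\lesssim N^{1/4}(1+[A])$.
\end{lemma}

\begin{proof}
A modular curve $C$ preserves the cusps, so $\cO(C)=(\deg C)(\xi_1+\xi_2)-\Gamma_C$ in $\Pic\otimes\Q$. For $C\ne\Delta$, the divisor $C\cdot\Delta$ therefore has class $c_C$ and degree $2\deg C-2\tr C$. Each cusp occurs in it with multiplicity at most $\deg C$. Let $Z_C$ be its non-cuspidal part. For an effective divisor $Z=\sum m_zz$ put $W(Z)=\sum m_z(h(z)+\log N)$. We claim that for $k\le g^2$ prime to $N$,
\begin{equation}\label{weights}
W(Z_{C_k})\lesssim k\quad(k>1),\qquad W(Z_{wC_k})\lesssim k+\sqrt{Nk}.
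\end{equation}

Elliptic curves with an endomorphism of degree $m$ and trace $t$, where $t^2<4m$, correspond to reduced forms $(a,b,c)$ of discriminant $t^2-4m$. Their $j$-invariants are integral, with $\log^+|j|\ll\sqrt m/a$. There are $\ll a^\varepsilon\gcd(a,t^2-4m)^{1/2}$ forms with given $a$. So the sum of $1+h(j)$ over these curves is $\ll m^{1/2+\varepsilon}$. For $C_k$ we have $m=k$ and $O(\sqrt k)$ values of $t$. The endomorphism is not scalar modulo $N$, since $4k<N^2$, so it preserves at most two subgroups of order $N$. For $wC_k$ we have $m=Nk$ and $N\mid t$, and the endomorphism determines the subgroup. This proves \eqref{weights}.

Write $n$ for the index of $C=C_n$ or $wC_n$. Splitting at $n=\deg A/[A]$ and using Cauchy--Schwarz gives
\begin{equation}\label{split}
\sum|a_C|\sqrt n\ll([A]\deg A)^{1/2}.
\end{equation}

(a) We have $C_nC_{n'}=\sum_{e\mid(n,n')}r_eC_{nn'/e^2}$ with $0\le r_e\le\psi(e)$. A product $CC'$ contains $\Delta$ only if $C=C'$, and then with multiplicity $\deg C$. By \eqref{weights}, $|\tr(CC')-g\,(C,C')|\lesssim nn'+\sqrt{Nnn'}$. Now sum and use \eqref{split}.

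(b) Parts (a) and (c) of Proposition~\ref{heights} give, for effective $Z$,
\begin{equation}\label{Znorm}
|Z|^2\ll\sum m_z^2\,(h(z)+\log N)+W(Z)^2/N .
\end{equation}
The multiplicities in $Z_{C_n}$ are $\lesssim1$, so $|c_{C_n}|\lesssim\sqrt n$ for $n\le g$, including $n=1$. By \eqref{split}, this disposes of the terms $C_n$ of $A$. For the terms $wC_n$ we may assume $a_C\ge0$. Here $4n<N$ forces $t=0$. A quadratic order has only one primitive element of trace zero up to sign, so the divisors $Z_{wC_n}$ are reduced and pairwise disjoint. Then \eqref{weights}--\eqref{Znorm} give
\[ \Big|\sum a_CZ_C\Big|^2\lesssim\sum a_C^2\sqrt{Nn}+\Big(\sum a_C\sqrt n\Big)^2\ll\sqrt N\,([A]^2+[A]).\qedhere \]
\end{proof}

\subsection{Other curves on $X\times X$}\label{ssec:curves}

Let $C\subset(X\times X)_\C$ be an irreducible curve of degrees $a,b\ge1$ over the two factors. It induces an operator $T_C\in\T$ and is numerically equivalent to $b\xi_1+a\xi_2-\Gamma_{T_C}$. Recall that $\Gamma_T\cdot\xi_i=0$ and $\Gamma_S\cdot\Gamma_T=-2\tr(ST)$.

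\begin{lemma}\label{curves}
If $C\notin\cC$, then $\tr T_C^2\ll ab\log^2N$.
\end{lemma}

\begin{proof}
Adjunction and Riemann--Hurwitz give $C^2\ge-(2g-2)\min(a,b)$. Since $C^2=2ab-2\tr T_C^2$, this suffices when $\max(a,b)\ge g$. So let $a,b<g$. Then $C$ is not modular.

The two projections of $C$ have monodromy groups of index at most $a$ and $b$ in $\Gamma_0(N)$. A proper subgroup of $\SL_2(\Z/\ell^2)$ has index at least $\ell$. Hence the primes $\ell\ne N$ for which one of the two groups fails to surject onto $\SL_2(\Z/\ell^2)$ have product at most $ab$. Choose a prime $\ell\ll\log N$ outside this set. For $m=\ell,\ell^2$, the cycles $C_m\circ C$ and $C\circ C_m$ then have irreducible supports. They are numerically equivalent, because $\T$ is commutative.

Suppose that the supports coincide. Then $C$ commutes with all powers of $C_m$ as a relation. The orbit of a non-cuspidal point under these powers is infinite, so $C$ relates cusps only to cusps. Let $\tilde C$ be the preimage of $C$ in $\HH^2$. Consider the points at which some branch of $\tilde C$ ramifies over the first factor, and let $\Sigma\subset X$ be the finite set of their second coordinates. The analogous sets for $C\circ C_m$ and $C_m\circ C$ are $\Sigma$ and $C_m(\Sigma)$. So $\Sigma=C_m(\Sigma)$, and $\Sigma$ is empty. The same holds with the factors exchanged. Each component of the normalization of $\tilde C$ is thus an unramified covering of both copies of $\HH$, and so is the graph of an automorphism of $\HH$. This automorphism commensurates $\Gamma_0(N)$. Hence $C$ is modular, a contradiction.

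The two cycles therefore have non-negative intersection number. With $|S|=(\tr S^2)^{1/2}$, this says $|C_mT_C|\le\psi(m)\sqrt{ab}$. From $\ell+1=C_\ell^2-C_{\ell^2}$ and $\|C_\ell\|_\infty\le\ell+1$ we obtain $|T_C|\le(2\ell+1)\sqrt{ab}$.
\end{proof}

\subsection{A Vojta-type inequality}\label{ssec:vojta}

We use three facts about the arithmetic volume on the surface $X\times X$ and its modifications; see \cite{Yua08,Yua09,Che10} and, for adelic bundles, \cite[\S5.2]{YZ}. For nef $\bar A,\bar B$ we have $\vol(\bar A)=\bar A^3$ and $\vol(\bar A-\bar B)\ge\bar A^3-3\bar A^2\bar B$. Moreover a big $\bar M$ pulls back, on some modification, to $\bar A+\bar E$ with $\bar A$ nef, $\bar E$ effective and $\bar A^3$ arbitrarily close to $\vol(\bar M)$.

Let $\bar L(c)$ denote $\bar L$ with its metric at infinity multiplied by $e^{-c}$. Then $\bar L(c)^3=\bar L^3+3cL^2$.

\begin{lemma}\label{volume}
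Let $\bar L=d_1\bar\xi_1+d_2\bar\xi_2+\sigma p_2^*\bar\Theta+\bar\Gamma_T$, where $d_1,d_2,\sigma>0$ and $T$ are rational. If $L$ is ample, then $\vol(\bar L(c))\ge\bar L(c)^3$ for all large $c$.
\end{lemma}

\begin{proof}
Put $\bar B=p_1^*\bar\Theta$ and $\bar M_u=\bar L(c)+u\bar B$. For a large integer $u_0$, the bundle $u_0\bar B+\sigma p_2^*\bar\Theta+\bar\Gamma_T$ comes from a canonically metrized ample symmetric bundle on $J\times J$. So $\bar L+u_0\bar B$ is nef. Take $c$ so large that $\bar L(c)$ is big and $2gc\ge u_0\bar\Theta^2$.

For rational $u\in[0,u_0]$, decompose $\bar M_u$ as $\bar A+\bar E$. The projection formula gives
\[ \bar E\bar M_u\bar B=\bar E(\bar L+u_0\bar B)\bar B+\big(2gc-(u_0-u)\bar\Theta^2\big)(E\cdot\xi_1)\ge0 . \]
Also $\bar E\bar A\bar B\ge0$, so $\bar A^2\bar B\le\bar M_u^2\bar B$. Since $\vol(\bar M_{u-\tau})\ge\vol(\bar A-\tau\bar B)$, we obtain
\[ \vol(\bar M_{u-\tau})\ge\vol(\bar M_u)-3\tau\bar M_u^2\bar B \]
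for rational $\tau\in(0,u]$. Summing over finer and finer partitions of $[0,u_0]$ yields
\[ \vol(\bar M_0)\ge\bar M_{u_0}^3-3\int_0^{u_0}\bar M_u^2\bar B\,du=\bar M_0^3.\qedhere \]
\end{proof}

\begin{lemma}\label{discs}
Let $x\in X(\Qb)$ have $j_0=j(x)\ne0,1728,\infty$. There are radii $r_v\le1$ with $\sum_v\log(1/r_v)\ll h(x)+\log N$ such that $j\colon X\to\mathbb P^1$ has a $v$-adic analytic section through $x$ over the disc $|j-j_0|_v<r_v$.
\end{lemma}

\begin{proof}
Take $r_v=\min(1,|j_0|_v,|j_0-1728|_v)$ at infinite places, where the claim is clear. At finite places multiply this by $|6N|_v^{c}$, for a large absolute constant $c$. If $|j_0|_v>1$, the quotient $q/q_0$ of Tate parameters has an analytic $N$-th root on the disc, which suffices.

If $|j_0|_v\le1$, take a smooth Weierstrass model with invariant $j_0$ over the integers of $\C_v$. By changing $a_4$ and $a_6$, multiply $c_4$ by $(j/j_0)^{1/3}$ and $c_6$ by $((j-1728)/(j_0-1728))^{1/2}$. The resulting family has invariant $j$. On each smaller closed disc it is constant modulo $N^3\pi$, for some $|\pi|_v<1$. By smoothness, a given point of order $N$ extends to a section $P$ that is constant modulo $N^3\pi$. In the formal group we have $NP=NP'$ with $P'\equiv0$ modulo $N^2\pi$. Then $P-P'$ is a torsion section through the given point.
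\end{proof}

\begin{proposition}\label{vojta}
Let $x,y\in X(\Qb)$ satisfy $\sqrt N\le h(x)\le h(y)$, and put $\rho=\sqrt{h(y)/h(x)}$. Let $T\in\T$ satisfy
\begin{equation}\label{body}
\|T\|_2\le1,\qquad|\tr(TC)|\le\rho\sqrt N\deg C\quad\text{for all }C\in\cC .
\end{equation}
Then
\[ |\ip{Tx}y|\lesssim\big(\sqrt N/h(x)\big)^{1/3}\sqrt{h(x)h(y)} . \]
\end{proposition}

The case $x=y$ is allowed.

\begin{proof}
By density and symmetry we may take $T$ rational and bound $\ip{Tx}y$ from above. Put $\kappa=\sqrt N\log^2N$. Choose rational $d_1\in[\kappa\rho,2\kappa\rho]$ and $d_2\in[\kappa/\rho,2\kappa/\rho]$, and set
\[ \bar D=d_1\bar\xi_1+d_2\bar\xi_2,\qquad\bar L_\pm=\bar D+\sigma p_2^*\bar\Theta\pm\bar\Gamma_T . \]
Here the rational number $\sigma>0$ is so small, in terms of all other data, that its contributions below are absorbed by the error terms.

\emph{Step 1: ampleness.} The bundles $\frac12D\pm\Gamma_T$ have positive square and positive degree on the fibres. They have positive degree on each $C\in\cC$ by \eqref{body}. For any other curve, $\frac12D\cdot C\ge\kappa\sqrt{ab}$, whereas $|\Gamma_T\cdot C|\ll\sqrt{Nab}\log N$ by Lemma~\ref{curves}. By the Nakai--Moishezon criterion they are ample, and so are $L_\pm$.

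\emph{Step 2: a bound for all sections.} Let $n$ be large and divisible. For a non-zero section $s$ of $nL_\pm$ over $\Q$, put $\lambda(s)=\sum_v\log\sup\|s\|_v$. There are roots of unity $\zeta,\zeta'$ such that $s$ has no zero on $j^{-1}(\zeta)\times j^{-1}(\zeta')$. Fibres of $j$ have class $0$, so the $\bar\Gamma_T$-height has average $0$ on this set. The $\bar\Theta$-heights there are $O(\log N)$. The product formula gives
\begin{equation}\label{all}
\lambda(s)\ge-n\lambda_0,\qquad\lambda_0=2d_1/N .
\end{equation}

\emph{Step 3: sections of low order at $(x,y)$.} Let $r_v,r_v'$ be the radii of Lemma~\ref{discs} for $x,y$. Choose $\Q$-linearly independent numbers $H_x\asymp h(x)$ and $H_y\asymp h(y)$ exceeding $\sum\log(1/r_v)$ and $\sum\log(1/r'_v)$. Use the local coordinates $z_1=j-j(x)$ and $z_2=j-j(y)$. The \emph{leading exponent} of a section $s$ of $nL_-$ is the pair $(i,k)$ that minimizes $iH_x+kH_y$ among the monomials $z_1^iz_2^k$ in its expansion.

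Consider a closed $v$-adic bidisc with radii slightly below $r_v,r'_v$. Write $s=Fe$, where $e$ is a nowhere vanishing analytic section on a slightly larger bidisc. Let $F_{ik}$ be the leading coefficient of $F$. At a finite place, the discs avoid the supports of $\mu_v$ and $\beta_v$. So $\log\|e\|_v$ is harmonic on discs in each variable, hence constant, and the Gauss norm bounds $F_{ik}$. At an infinite place, Jensen's formula bounds $\log|F_{ik}z_1^iz_2^k|$ on the boundary torus by the mean of $\log|F|$ there. As $\bar\Gamma_T$ is flat in each variable, the mean of $\log\|e\|$ differs from its value at the centre by $O(nd_1/N)$. Letting the radii tend to $r_v,r_v'$, we get
\[ \log\|F_{ik}\,e(x,y)\|_v\le\log\sup\|s\|_v-i\log r_v-k\log r'_v , \]
with an additional $O(nd_1/N)$ at infinite places. The vector $F_{ik}\,e(x,y)$ is algebraic and independent of $e$. The product formula gives
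\begin{equation}\label{jets}
\lambda(s)\ge nt-iH_x-kH_y,\qquad t=\ip{Tx}y-c_0\frac\kappa N\sqrt{h(x)h(y)},
\end{equation}
with $c_0$ absolute. It remains to bound $t$, and we may assume $t>0$.

We have $t\le\sqrt g\,|x||y|$, so $t/H_x=o(d_1)$ and $t/H_y=o(d_2)$. The ample bundle $n(L_--\frac12D)$ has a section that is non-zero at $(x,y)$. Multiply it by sections of $\frac n2d_1\xi$ and $\frac n2d_2\xi$ with prescribed orders at $x$ and $y$. This shows that every $(i,k)$ with $iH_x+kH_y\le nt/2$ is a leading exponent over $\Qb$. By \eqref{jets}, the sections with $\lambda(s)<nt/2$ therefore lie in a subspace of codimension at least
\[ m_n=\frac{n^2t^2}{8H_xH_y}. \]

\emph{Step 4: counting.} The sections of $nL_\pm$ of norm at most $1$ at all finite places form a lattice, of rank asymptotic to $n^2L_\pm^2/2$. By \eqref{all}, its successive minima are at least $e^{-n\lambda_0}$. For $L_-$, at least $m_n$ of them are at least $e^{nt/2}$. Counting lattice points by means of successive minima gives, for $c\ge t$,
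\[ \vol(\bar L_+(c))\le3L_+^2(c+\lambda_0),\qquad\vol(\bar L_-(c))\le3L_-^2(c+\lambda_0)-\frac{3t^3}{8H_xH_y}. \]
Apply Lemma~\ref{volume} to both bundles and add. The terms involving $c$ cancel, and so do the terms of odd degree in $\bar\Gamma_T$. With the nef bundle $\bar D'=\bar D+\sigma p_2^*\bar\Theta$, we are left with
\[ \frac{3t^3}{8H_xH_y}\le3(L_+^2+L_-^2)\lambda_0-2\bar D'^3-6\bar D'\bar\Gamma_T^2 . \]
By Proposition~\ref{heights}(d), the right side is at most $O_\varepsilon(N^\varepsilon d_1)$. Hence $t^3\lesssim\sqrt N\rho\,h(x)h(y)$, as required.
\end{proof}

\section{Exceptional points of large height}\label{sec:large}

Fix $0<\delta<1/10$ and put $\eta=N^{-\delta/4}$. Call $x\in X(\Qb)$ \emph{large} if it is non-CM and $h(x)\ge N^{1/2+\delta}$. For large $x,y$, let $\rho_{xy}\ge1$ be the square root of the ratio of their heights. Define $S_{xy}\in\T$ by
\[ (S_{xy})_f=\frac{g\,\ip{x_f}{y_f}}{\sqrt{h(x)h(y)}},\qquad\text{so that}\qquad\frac1g\tr(S_{xy}T)=\frac{\ip{Tx}y}{\sqrt{h(x)h(y)}} . \]
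By Proposition~\ref{vojta}, this linear form is at most $\eta$ on the convex body \eqref{body}. The polar of that body is the convex hull of the unit ball and the operators $\pm gC/(\rho_{xy}\sqrt N\deg C)$. So there is a formal sum $A_{xy}$ with
\begin{equation}\label{approx}
\|S_{xy}-A_{xy}\|_2\le\eta,\qquad\deg A_{xy}\le\eta\sqrt N/\rho_{xy}.
\end{equation}
Call a formal sum \emph{short} if its degree is at most $2\eta\sqrt N$. For short sums, Lemma~\ref{hecke}(a) gives
\begin{equation}\label{orth}
[A]=\|A\|_2+o(1),\qquad\tfrac1g\tr(AB)=(A,B)+o(1)\quad\text{if }[A],[B]\ll1 .
\end{equation}

\subsection{One point}

The height of a large point is spread evenly over the newforms.

\begin{proposition}\label{flat}
If $x$ is large, then $\|S_{xx}-\theta\|_2=o(1)$.
\end{proposition}

\begin{proof}
The sum $A=A_{xx}-\theta\Delta$ is short. Proposition~\ref{heights} and Lemma~\ref{hecke}(b) give
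\[ \Big|\frac1g\tr\big((S_{xx}-\theta)A\big)\Big|\ll\frac{|c_A|}{\sqrt{h(x)}}+\frac{\sqrt N\log N}{h(x)}\lesssim N^{-\delta/2}(1+[A]). \]
By \eqref{approx} and \eqref{orth}, $\|A\|_2^2=o(1+\|A\|_2)$. Hence $\|A\|_2=o(1)$.
\end{proof}

Since $(S_{xy})_f^2\le(S_{xx})_f(S_{yy})_f$, it follows that $\|S_{xy}\|_2$ and $[A_{xy}]$ are bounded. It also follows that any set of $o(g)$ newforms contributes $o(1)$ to $\|S_{xy}\|_2^2$.

\subsection{Two points}

For divisors put $(\sum m_zz,\sum m'_zz)=\sum m_zm_z'$. If $x$ is non-CM, the divisors $C_nx$ and $wC_nx$ are reduced and pairwise disjoint, so $(Ax,Bx)=(A,B)$. Let $x,y$ be large, and let $D,D'$ be effective divisors supported on $\bigcup_{C\in\cC}Cx$ and $\bigcup_{C\in\cC}Cy$. By Theorem~\ref{isog}(b) and Proposition~\ref{heights}(a),(c),
\begin{equation}\label{mum}
\frac{\ip D{D'}}{\sqrt{h(x)h(y)}}\le(\theta+o(1))\,(D,D')+O\Big(\frac{\rho_{xy}\deg D\deg D'}N\Big).
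\end{equation}

If $x$ lies above a rational point of $X_0(N)^*$, then $x+wx$ is a rational divisor. For the newforms of Theorem~\ref{rankone} we have $x_f=\frac12(x+wx)_f$. So for these $f$, the vectors $x_f$ of all such points lie on one line.

Let $m(x,y)$ be the degree of the correspondence $C_0=C_n$ or $wC_n$ with $y\in C_0x$, and put $m(x,y)=\infty$ if there is none.

\begin{lemma}\label{pair}
Let $x,y$ be large points above distinct rational points of $X_0(N)^*$. Then $1/m(x,y)=o(1)$. Moreover there is a formal sum $B_{xy}$ with non-negative coefficients such that
\[ \|S_{xy}+B_{xy}\|_2=o(1),\qquad\deg B_{xy}\le\eta\sqrt N/\rho_{xy}. \]
\end{lemma}

\begin{proof}
Write $A_{xy}=A-B$, where $A,B$ have non-negative coefficients and disjoint supports. Put $m=m(x,y)$. By \eqref{approx}, \eqref{orth} and \eqref{mum},
\[ [A]^2+o(1)=\frac{\ip{Ax}y}{\sqrt{h(x)h(y)}}\le\theta\,(Ax,y)+o(1)\le\frac{\theta[A]}{\sqrt m}+o(1). \]
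So $[A]\le\theta/\sqrt m+o(1)$. If $1/m=o(1)$, we can take $B_{xy}=B$.

Suppose instead that $m$ is bounded along a sequence of levels. Then $h(y)\sim h(x)$. Write $C_0x=y+D$. By Proposition~\ref{flat} and \eqref{orth},
\[ \ip{Bx}{C_0x}/h(x)=\theta\,(B,C_0)+o(1). \]
By \eqref{mum}, $\ip{Bx}D/h(x)\le\theta\,(B,C_0)+o(1)$. Subtracting gives $\ip{Bx}y/h(x)\ge-o(1)$. The left side is $-[B]^2+o(1)$, so $[B]=o(1)$. Since $y\ne x,wx$, we have $m\ge3$. Therefore $\|S_{xy}\|_2^2\le\theta^2/3+o(1)$.

On the other hand, $(S_{xy})_f^2=(S_{xx})_f(S_{yy})_f$ for at least $0.35\,g$ newforms. By Proposition~\ref{flat}, $\|S_{xy}\|_2^2\ge0.35\,\theta^2-o(1)$. This is a contradiction.
\end{proof}

\subsection{Three points}

\begin{proposition}\label{three}
For $N$ large in terms of $\delta$, at most two exceptional points of $X_0(N)^*$ have large lifts.
\end{proposition}

\begin{proof}
Let $x_1,x_2,x_3$ be large lifts of three distinct exceptional points, with heights $h_1\le h_2\le h_3$. Abbreviate $S_{ik}=S_{x_ix_k}$, and put $A=B_{x_1x_2}$ and $B=B_{x_2x_3}$. We estimate in two ways the number
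\[ \Sigma=\frac{\ip{Ax_1}{Bx_3}}{\sqrt{h_1h_3}}=\frac1g\sum_fA_fB_f(S_{13})_f . \]

\emph{Upper bound.} Since $\rho_{x_1x_3}=\rho_{x_1x_2}\rho_{x_2x_3}$, the error term in \eqref{mum} is $O(\eta^2)$. The number $(Ax_1,Bx_3)$ vanishes unless $m=m(x_1,x_3)$ is finite, so suppose $x_3\in C_0x_1$ with $\deg C_0=m$. The points of all the $C_nx_1$ and $wC_nx_1$ form two copies of a restricted product of regular trees. By symmetry, $(Ax_1,Bz)$ is the same for all $z\in C_0x_1$. By the standard bound for trees, $C_0$ acts on square-summable functions on this set with norm $\ll m^{1/2+\varepsilon}$. Hence, by Lemma~\ref{pair},
\[ (Ax_1,Bx_3)=\frac{(Ax_1,C_0Bx_1)}m\ll m^{-1/3}[A][B]=o(1). \]
So $\Sigma\le o(1)$.

\emph{Lower bound.} There is a set $\Omega$ of $g-o(g)$ newforms on which $S_{ii}-\theta$, $A+S_{12}$ and $B+S_{23}$ are uniformly $o(1)$. By \eqref{mum} and \eqref{orth},
\[ \frac1g\sum_fA_f^2(S_{11})_f=\frac{|Ax_1|^2}{h_1}\le\theta[A]^2+o(1)=\theta\|S_{12}\|_2^2+o(1). \]
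The terms with $f\in\Omega$ already sum to $\theta\|S_{12}\|_2^2+o(1)$, so the others sum to $o(1)$. The same holds for $B$ and $x_3$. By Cauchy--Schwarz, the newforms outside $\Omega$ contribute $o(1)$ to $\Sigma$. Therefore
\[ \Sigma=\frac{\theta^3}g\sum_{f\in\Omega}\pi_f+o(1), \]
where $\pi_f$ is the product of the cosines of the three angles between the vectors $(x_i)_f$.

For collinear vectors $\pi_f=1$. In general $\pi_f\ge-1/8$. Indeed, if $\pi_f<0$, we may change the signs of the three unit vectors so that all cosines are negative. The sum of the vectors has non-negative square, so the absolute values of the cosines add up to at most $3/2$. Theorem~\ref{rankone} now gives $\Sigma\ge(0.35-0.65/8)\,\theta^3-o(1)$. This contradicts the upper bound.
\end{proof}

\section{Exceptional points of small height}\label{sec:small}

Fix an embedding $\Qb\subset\C$. By Mazur's theorem \cite{Maz78}, an exceptional point has two conjugate quadratic lifts $x,wx$. It is determined by its two \emph{invariants} $j_1=j(x)$ and $j_2=j(wx)$. Call it \emph{small} if $h(x)\le2N^{1/2+\delta}$.

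\begin{lemma}\label{cusp}
The invariants of a small exceptional point are algebraic integers, and $\log|j_1|,\log|j_2|\gg N^{1/2-\delta}$.
\end{lemma}

\begin{proof}
At a pole of $j_1$, one of the two Tate parameters has $N$ times the valuation of the other. This would give $h(x)\gg N$. So $j_1$ is integral. If $\Q(j_1)$ is imaginary, then $|j_1|=|j_2|$, and Theorem~\ref{isog}(a) gives $\log|j_1|\gg\sqrt N$.

If $\Q(j_1)$ is real, represent $j_i$ by $\Lambda_i=\Z+\Z\tau_i$, where $\tau_i$ has real part $0$ or $\frac12$ and imaginary part $y_i\ge\frac12$. Then $\log^+|j_i|=2\pi y_i+O(1)$, so $y_i\ll N^{1/2+\delta}$. Let $\lambda\Lambda_2\subset\Lambda_1$ have index $N$. Both lattices are stable under complex conjugation and have no CM, so $\bar\lambda=\pm\lambda$. If $\lambda$ is real, it is an integer dividing $N$ and $y_2/y_1=N^{\pm1}$, which is impossible. So $\lambda=cy_1\sqrt{-1}$ with $c\in\Z$, and $N=c^2y_1y_2$. Now $\lambda\cdot2y_2\sqrt{-1}=-2N/c$ lies in $\Lambda_1$, and $c^2\le4N$. Hence $|c|\le2$ and $y_1y_2\ge N/4$.
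\end{proof}

\subsection{Runge's method for two points}

The \emph{size} of a $\Q$-irreducible variety $V\subset\mathbb A^4$ is its degree plus the logarithmic height of its Chow form. The size of an integer polynomial is its degree plus the logarithm of its largest coefficient in absolute value. Let $V$ have dimension $r$ and size at most $D\ge2$. We need three standard facts.

\begin{itemize}
\item[(E1)] The components of the intersection of $V$ with a hypersurface of size at most $D'$ have size $(DD')^{O(1)}$. This is the arithmetic B\'ezout theorem \cite[\S2]{KPS01}.
\item[(E2)] Specializing the Chow form gives a finite linear projection $\pi\colon V\to\mathbb A^r$ over $\Q$ with $h(z)\ll h(\pi z)+D^{O(1)}$. Taking fibres above roots of unity shows that points of height $D^{O(1)}$ are Zariski dense in $V$. Taking fibres above integer points shows that, outside any hypersurface over $\Q$ of degree $B$ not containing $V$, there is a point of $V$ of degree at most $D$ and height $D^{O(1)}+O(\log B)$.
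\item[(E3)] The affine Hilbert function of $V$ satisfies $\binom{k+r}r\le H(k)\le D\binom{k+r}r$ \cite{Cha89}.
\end{itemize}

\begin{proposition}\label{runge}
Let $\delta$ be a sufficiently small absolute constant. Let $j_1,j_2$ and $j_3,j_4$ be the invariants of two small exceptional points. Then $j_1$ is related to $j_3$ or $j_4$ by a cyclic isogeny of degree at most $N^{1/10}$.
\end{proposition}

\begin{proof}
Use the coordinates $u_i=1/j_i$ on $\mathbb A^4$, and let $u^*$ be the given point. Put $R=\lceil N^{3\delta}\rceil$. Call $V$ \emph{free} if no $u_i$ is algebraic over $\Q$ on $V$ and no modular relation $\Phi_m(1/u_i,1/u_l)=0$ with $i\ne l$ holds on $V$. We prove the following for an absolute constant $c$.

\smallskip
\emph{Claim. Let $V\ni u^*$ be free, of size at most $D$, where $D\ge R$ and $D^c\le N^{1/10}$. Then $u^*$ lies on a proper subvariety of $V$ of size at most $D^c$.}
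\smallskip

Grant the claim and start with $V=\mathbb A^4$. If $\delta$ is small, at most four steps lead to a variety $V\ni u^*$ of size $R^{O(1)}\le N^{1/10}$ that is not free. An algebraic coordinate would have height $R^{O(1)}$ by (E2), contrary to Lemma~\ref{cusp}. So $V$ dominates a curve $\Phi_m(1/u_i,1/u_l)=0$, and $m\le\deg V\le N^{1/10}$. The pair $\{i,l\}$ is not $\{1,2\}$ or $\{3,4\}$, for which the least isogeny degree is $N$. The proposition follows after applying a Galois automorphism if necessary.

To prove the claim, choose a prime $n$ with $D^{c_1}\le n\le2D^{c_1}$, where $c_1$ is a large absolute constant. The exponents $O(1)$ below do not depend on $c_1$. Taking $c$ large afterwards makes all quantities $n^{O(1)}$ at most $N^{1/10}$.

\emph{Step 1: a covering.} Let $E_i$ have invariant $1/u_i$, where $u_i\ne0,1/1728$. Consider the pairs $(\pm\alpha,\pm\beta)$ of isomorphisms
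\[ \alpha\colon E_1[n]\to E_2[n],\qquad\beta\colon E_3[n]\to E_4[n] \]
that raise the Weil pairing to the $N$-th power. There are $\nu=(\#\mathrm{PSL}_2(\F_n))^2\ge n^6/5$ of them.

For a point $P$ of order $n$ on a Weierstrass model, put $\mathsf x(P)=n^2(12x(P)+b_2)c_6/c_4^2$. This does not depend on the model, and it determines $\pm P$. Its Tate expansions lie in $\Z[\zeta_n][[q^{1/n}]]$, and $|\mathsf x(P)|\le n^{O(1)}(1+|u|)$ for all complex $u=1/j$. Since $\Z[[q]]=\Z[[u]]$, it is integral over $\Z[u]$. Put
\[ \omega=\sum_{P\ne0}G\big(\mathsf x(P),\mathsf x(\alpha P)\big)+\sum_{Q\ne0}G'\big(\mathsf x(Q),\mathsf x(\beta Q)\big). \]
The set of points $(\mathsf x(P),\mathsf x(\alpha P))$ determines $\pm\alpha$. So we can choose integer polynomials $G,G'$ of size $n^{O(1)}$ such that $\omega$ takes $\nu$ distinct values above $u^*$. The monic polynomial with the $\nu$ branches of $\omega$ as roots has coefficients in $\Z[u_1,\dots,u_4]$ and size $n^{O(1)}$.

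The two given isogenies of degree $N$ define one pair $(\pm\alpha,\pm\beta)$ above $u^*$. They are unique up to sign, so the corresponding value $\omega^*$ lies in $\Q(u^*)$, a field of degree at most $4$. The matrices of $\alpha,\beta$ in bases $(\zeta_n,q_i^{1/n})$ define an expansion $\hat\omega\in\Z[\zeta_n][[q_1^{1/n},\dots,q_4^{1/n}]]$ with value $\omega^*$. This ring is free over $\Z[[u_1,\dots,u_4]]$, with a basis of fewer than $n^5$ monomials $e_b$ in $\zeta_n$ and the $q_i^{1/n}$. Write
\[ \hat\omega^a=\sum_be_b\,\phi_{ab}(u)\qquad(0\le a<\nu). \]
By the Tate expansions, the $\phi_{ab}$ are holomorphic and bounded by $\exp(n^{O(1)})$ on a polydisc of absolute radius.

\emph{Step 2: an auxiliary function.} Let $k$ be a large fixed power of $n$. Take $H(k)$ monomials of degree at most $k$ that are linearly independent on $V$. We seek $F=\sum_{a<\nu}P_a(u)\,\omega^a$, with the $P_a$ in the span of these monomials and not all zero. We require that for every $b$, the part of $\sum_aP_a\phi_{ab}$ of degree less than $Rk$ vanishes on $V$.

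There are $\nu H(k)$ unknowns. By (E3), there are at most $n^5H(Rk)\le n^5DR^4H(k)$ independent conditions over $\Q$. So a solution exists once $n>5DR^4$. By (E2), the solution space is cut out by linear forms of height $n^{O(1)}$, obtained by evaluating at points of $V$ of height $D^{O(1)}$. By Cramer's rule, there is a solution with integer polynomials $P_a$ of size $n^{O(1)}$.

Let $F^*$ be its value at $(u^*,\omega^*)$. Only terms of degree at least $Rk$ contribute to $F^*$, so Lemma~\ref{cusp} gives
\[ \log|F^*|\le-c_2RkN^{1/2-\delta}+n^{O(1)} \]
with $c_2>0$ absolute. On the other hand, $F^*$ has degree at most $4$ and, by the choice of $k$, height $O(kN^{1/2+\delta})$. Since $R\ge N^{3\delta}$, Liouville's inequality forces $F^*=0$. So the product $\mathcal N(u)$ of the $\nu$ branches of $F$ vanishes at $u^*$. It is an integer polynomial of size $n^{O(1)}$.

\emph{Step 3: non-vanishing.} By (E1), it suffices to show that $\mathcal N$ does not vanish on $V$. Use (E2) to choose $z\in V$ outside the following hypersurfaces: the zero sets of one non-zero $P_a$, of the discriminant of $\omega$ and of the $u_i(1-1728u_i)$; the modular relations of degree at most $n$; and the loci where some $1/u_i$ is a CM invariant of discriminant at least $-n$. None of them contains $V$, and their total degree is $n^{O(1)}$. So $z$ has degree at most $D$ and height $D^{O(1)}+O(\log n)$.

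For $c_1$ large, Theorem~\ref{isog}(a) shows that the four elliptic curves at $z$ are pairwise non-isogenous. They are non-CM, because a CM invariant of discriminant $-d$ has a conjugate of absolute value $e^{\pi\sqrt d}+O(1)$. By Theorem~\ref{isog}(c), the $\nu$ distinct values of $\omega$ above $z$ are conjugate over $\Q(z)$. None of them is a root of the non-zero polynomial $F(z,\cdot)$, whose degree is less than $\nu$. Hence $\mathcal N(z)\ne0$.
\end{proof}

\subsection{Isogenous points}

We now fix $\delta$ as in Proposition~\ref{runge}.

\begin{proposition}\label{two}
For large $N$, at most two exceptional points of $X_0(N)^*$ have height less than $N^{1/2+\delta}$. Their invariants are integral and lie in one isogeny class.
\end{proposition}

\begin{proof}
Let $j_1,j_3$ be invariants of small exceptional points, with conjugates $j_2,j_4$. Call $j_1$ and $j_3$ \emph{neighbours} if they are $\ell$-isogenous for a prime $\ell\le N^{1/10}$. In that case $j_2$ and $j_4$ are $\ell$-isogenous too. Indeed, an automorphism moving only one of $j_1,j_3$ would give an isogeny of degree prime to $N$ between two conjugate invariants.

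We show that $j_1$ has at most one neighbour. Let $\tau_i$ represent $j_i$ in the standard fundamental domain, with imaginary part $y_i\gg N^{1/2-\delta}$. Since $y_1y_3>\ell$ and $y_2y_4>\ell$, both isogenies are given by upper triangular matrices. So $y_3=ry_1$ and $y_4=r'y_2$ with $r,r'\in\{\ell,1/\ell\}$. By integrality and Theorem~\ref{isog}(b),
\[ y_3+y_4=y_1+y_2+O(\log N). \]
This forces $r'=1/r$, and then $ry_1-y_2=O(\log N)$. As $\ell$ varies, distinct values of $r$ differ by at least $N^{-1/5}$. So $j_1$ determines $r$. If $r=\ell$ then $j_3=j(\ell\tau_1)$, and otherwise $j_4=j(\ell\tau_2)$. Either way $j_3$ is determined.

Now take two distinct exceptional points of height less than $N^{1/2+\delta}$. By Proposition~\ref{runge}, we may label their invariants so that $j_1$ and $j_3$ are joined by a cyclic isogeny of degree $m$, with $1<m\le N^{1/10}$. Factor it into isogenies of prime degree. The isogeny class is a restricted product of trees, one for each prime, and the Galois group acts on each tree. In the trees at primes other than $N$ it fixes the vertices of $j_1$ and $j_3$, and hence the path between them. So each intermediate invariant is quadratic and $N$-isogenous to its conjugate. It belongs to an exceptional point, which is small by Theorem~\ref{isog}(b). An intermediate invariant would have two neighbours. So $m$ is prime, and $j_3$ is the unique neighbour of $j_1$. This leaves no room for a third point. Integrality is part of Lemma~\ref{cusp}.
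\end{proof}

\begin{proof}[Proof of the Main Theorem]
Propositions~\ref{three} and~\ref{two} give the assertions on exceptional points. The curve $X_0(N)^*$ has one cusp and, by Proposition~\ref{cm} below, at most $13$ rational CM points. So it has at most $1+13+4=18$ rational points.
\end{proof}

\appendix
\section{Classification of the rational CM points}\label{app}

The following is well known; compare \cite{Gal99}.

\begin{proposition}\label{cm}
For large primes $N$, the rational CM points of $X_0(N)^*$ correspond bijectively to those of the $13$ imaginary quadratic orders of class number one in which $N$ splits.
\end{proposition}

\begin{proof}
A lift $(E,G)$ of such a point is defined over a quadratic field. So $\cO=\End(E)$ is one of the finitely many orders of class number at most $2$. By the theory of complex multiplication, $G$ is stable under a subgroup of bounded index in $(\cO/N)^\times$. For large $N$ this subgroup contains a non-scalar element. Hence $N$ splits in $\cO$, and $G=E[\mathfrak n]$ for a prime $\mathfrak n\mid N$. The pairs of this form make up a single Galois orbit, whose size is twice the class number of $\cO$. So the class number is one. Conversely, in that case $w$ exchanges the two pairs, which therefore give one rational point.
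\end{proof}

If $N$ is large and splits in all nine imaginary quadratic fields of class number one, then $X_0(N)^*$ has $13$ rational CM points and a rational cusp. Such primes have positive density. So, as $N$ runs over the primes,
\[ 14\le\limsup_{N\to\infty}\#X_0(N)^*(\Q)\le18 . \]

\end{document}
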